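\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcorollary}[introthm]{Corollary}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}

\title[Analytic open billiards without symmetry]{Marked length spectrum rigidity for generic analytic open billiards without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study billiards in the exterior of three real-analytic strictly convex planar obstacles satisfying the non-eclipse condition. We prove that the marked length spectrum determines the table among all such tables, unless the table lies in a countable union of finite-dimensional sets. No symmetry is assumed. It follows that a generic analytic table with any number $m\ge3$ of obstacles is determined by its marked length spectrum. The proof combines a normal form for the roof function near a homoclinic orbit with a new a priori estimate for the cohomological equation on a horseshoe.
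\end{abstract}
\maketitle

\section{Introduction}

The periodic orbits of a hyperbolic system often determine its geometry. The model result, due to Otal \cite{Ot} and Croke \cite{Cr}, is that the marked length spectrum determines a negatively curved closed surface. B\'alint, De Simoi, Kaloshin and Leguil \cite{BDKL} asked whether the same is true of open dispersing billiards. Periodic trajectories miss open arcs of the obstacles, so a positive answer is possible only under an assumption such as analyticity. In this paper we answer the question for all analytic tables with three obstacles outside a countable union of finite-dimensional sets.

A \emph{table} is an ordered collection of $m\ge3$ disjoint compact convex sets $O_1,\dots,O_m\subset\R^2$ whose boundaries are real-analytic and have positive curvature. We always impose the \emph{non-eclipse condition}: the convex hull of two obstacles meets no other obstacle. Every periodic sequence of labels in which consecutive labels differ is then the itinerary of exactly one periodic trajectory. The \emph{marked length spectrum} assigns to each such sequence the length of that trajectory. A table is \emph{spectrally determined} if every table with the same marked length spectrum is its image under an isometry of the plane. The distance between two tables is the largest Hausdorff distance between corresponding obstacles, that is, the uniform distance between their support functions.

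\begin{introthm}\label{thmA}
The set of tables with three obstacles that are not spectrally determined is a countable union of sets of finite upper box dimension.
\end{introthm}

For $r>0$, let $\mc H_r$ be the Banach space of $2\pi$-periodic functions that are real on $\R$, holomorphic on $\{|\operatorname{Im}\theta|<r\}$ and continuous on its closure. The tables with support functions in $\mc H_r$ form an open subset of $\mc H_r^m$.

\begin{introcorollary}\label{corB}
For all $m\ge3$ and $r>0$, the spectrally determined tables are residual and prevalent among the tables in $\mc H_r^m$. For $m=3$, the same holds in every infinite-dimensional closed affine subspace of $\mc H_r^3$.
\end{introcorollary}

The competing table in Corollary~\ref{corB} is arbitrary. It need not be generic, close to the given table, or holomorphic on the same strip. We also obtain a statement with no exceptions.

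\begin{introcorollary}\label{corC}
For every table with three obstacles, the tables with the same marked length spectrum form a countable union of sets of finite upper box dimension.
\end{introcorollary}

The closest earlier result is due to De Simoi, Kaloshin and Leguil \cite{DKL}. They consider tables in which two obstacles are mirror images of each other and are both symmetric about their common normal. They show that the marked length spectrum separates the tables in an open dense subset of this class. The symmetries allow them to recover the two obstacles from the Birkhoff normal form of the orbit of period two, which otherwise carries too little information. Without symmetry, Osterman \cite{Os} proved that tables with the same marked length spectrum have collision maps that are analytically conjugate near a homoclinic orbit, and that the spectrum together with two obstacles determines the third. For smooth tables, Florio and Leguil \cite{FL} obtained a conjugacy on the trapped set that is smooth in the sense of Whitney. The remaining difficulty is to pass from a conjugacy to an isometry.

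We do not know whether the exceptional set in Theorem~\ref{thmA} is empty. Unlike the condition in \cite{DKL}, ours is neither explicit nor known to be open, so the theorem does not decide the question for a given table.

Our starting point is the base-roof rigidity of Erchenko, Vinhage and Yang \cite{EVY}. For a contact flow near a hyperbolic periodic orbit, they put the roof function in resonance form, as a function of the product $\xi\eta$ of the normal coordinates. They show that it then encodes the return map, and that coboundaries cannot change its resonant terms. We use the first fact to reduce the variation of a pair of isospectral tables to a scalar cohomological equation. The second fact reflects the invariance of the regions $\{|\xi\eta|<\mathrm{const}\}$ centered on an orbit. On a horseshoe there are such regions around every orbit, and comparing two of them forces solutions of our equation to be more analytic than they were assumed to be. This gives compactness, and hence finite dimension.

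\subsection*{Organization of the paper and outline of proofs}

In Section~\ref{sec:prelim}, we describe the billiard on the space of lines and recall its hyperbolic structure. In Section~\ref{sec:normal}, we show that isospectral tables are analytically conjugate near a homoclinic orbit. This is essentially the theorem of \cite{Os}. We give a short proof based on the roof function formula of \cite{EVY}, in the form that we need.

Each table foliates its phase space by the pencils of lines through a point of an obstacle. In Section~\ref{sec:webs}, we show that the conjugacy cannot match these foliations, with their natural weights, unless the tables are isometric. In Section~\ref{sec:estimate}, we prove the main estimate (Theorem~\ref{thm:estimate}) for cocycles built from functions constant along two such foliations. Separate analyticity arguments were applied to the Liv\v sic equation by de la Llave \cite{dlL}, and Lemma~\ref{lem:separate} uses Abel's elimination method from web geometry (see \cite{PP}). In Section~\ref{sec:rigidity}, we linearize the conjugacy equations and absorb the quadratic remainder by interpolation, a device also used in \cite{GL}. The results above follow.

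\section{Roof functions and slopes}\label{sec:prelim}

In this section we fix notation and recall standard properties of open billiards. Tables have three obstacles until Section~\ref{sec:final}.

\subsection{The collision map}

Let $e(\theta)=(\cos\theta,\sin\theta)$. We identify a table with its support functions $h_i(\theta)=\max_{P\in O_i}P\cdot e(\theta)$, regarded as one analytic function $h$ on a union of three circles. We write $\sigma$ for arc length on the boundary and $R=d\sigma/d\theta$ for the radius of curvature.

Let $\mc L$ be the cylinder of oriented lines. A line through $P$ with direction $e(\psi)$ has coordinates $(\psi,p)$, where $p=P\cdot e(\psi+\pi/2)$. We set $\beta=-p\,d\psi$.

Suppose that $z\in\mc L$ enters an obstacle transversally at a point $P$ with outer normal $e(\theta)$. Let $Tz=(\psi^+,p^+)$ be the reflected line. Define $\varphi\in(-\pi/2,\pi/2)$ by $e(\psi^+)=e(\theta+\varphi)$, so that $e(\psi)=-e(\theta-\varphi)$. Then $(\theta,\varphi)$ are local coordinates on $\mc L$, and $d\beta=d(\sin\varphi)\wedge d\sigma$. Our \emph{roof function} is
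\[
\tau=P\cdot\big(e(\psi)-e(\psi^+)\big)=-2h(\theta)\cos\varphi .
\]
Its sum along a periodic trajectory is the length of the trajectory. Since $dP$ is orthogonal to $e(\theta)$,
\begin{equation}\label{eq:exact}
T^*\beta-\beta=d\tau .
\end{equation}
The angles $\theta,\varphi$ are affine functions of $\psi,\psi^+$. Thus $\tau=S(\psi,\psi^+)$, where $S$ depends linearly on $h$, and \eqref{eq:exact} says that $\partial_1S=p$ and $\partial_2S=-p^+$. This generating function appears in \cite{BM}.

Let $J$ reverse the orientation of a line and put $I=JT$. Then $I(\theta,\varphi)=(\theta,-\varphi)$ and $ITI=T^{-1}$.

\subsection{Hyperbolicity}

A line that carries a segment of a trapped trajectory meets exactly two obstacles, and near it $T$ denotes reflection in the second one. These lines form a compact hyperbolic set without tangential collisions. It is coded by itineraries and depends continuously on the table \cite{Mor,PS}.

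At a trapped line $z$, choose unstable and stable vectors $e^u,e^s$ with $|d\beta(e^u,e^s)|=1$. The \emph{slope} at $z$ of a function $\vartheta$ with $d\vartheta(e^u)\,d\vartheta(e^s)\neq0$ is
\[
\frac12\log\left|\frac{d\vartheta(e^s)}{d\vartheta(e^u)}\right| .
\]
A different choice of vectors adds the same constant to all slopes at $z$.

\begin{lemma}\label{lem:slopes}
At every trapped line, the slopes of the functions $\theta\circ T^j$ are defined and strictly decreasing in $j\in\Z$.
\end{lemma}

\begin{proof}
Let $\ell_j$ be the distance between the collisions $j$ and $j+1$. With suitable signs, the transverse displacements $y_j=\pm R_j\cos\varphi_j\,d(\theta\circ T^j)$ satisfy the Jacobi equation \cite{CM}
\[
\frac{y_{j+1}-y_j}{\ell_j}-\frac{y_j-y_{j-1}}{\ell_{j-1}}=\frac{2y_j}{R_j\cos\varphi_j}.
\]
So the absolute value of the piecewise linear interpolation of a solution is convex. The solution given by $e^u$ is nonzero and tends to $0$ as $j\to-\infty$. Its absolute value is therefore positive and strictly increasing. In the same way, the absolute value of the solution given by $e^s$ is positive and strictly decreasing.
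\end{proof}

\subsection{A homoclinic orbit and nearby horseshoes}\label{sec:loop}

Let $o$ be the line from $O_2$ to $O_1$ that carries the orbit of period two. Consider the trajectory with itinerary $\dots2121\,3\,1212\dots$. Let $z_j$ be the line arriving at its $j$th collision, with $z_0$ arriving at $O_3$. Then $Iz_j=z_{-j}$. We put
\[
\Lambda_\infty=\{o,To\}\cup\{z_j:j\in\Z\}.
\]

Let $\Lambda_N$ be the set of trapped lines in whose itinerary the symbols $2$ and $3$ are never adjacent and two symbols $3$ are always at least $N$ places apart. These horseshoes decrease to $\Lambda_\infty$ as $N\to\infty$. Every past in $\Lambda=\Lambda_N$ has two continuations that separate within a bounded time. By bounded distortion along unstable curves, there is $\kappa>0$ such that for all $z\in\Lambda$ and all small $\rho>0$,
\begin{equation}\label{eq:perfect}
\text{some }z^*\in\Lambda\cap W^u_{\rm loc}(z)\text{ satisfies }\kappa\rho\le|z^*-z|\le\rho .
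\end{equation}

We also use the following consequence of the non-eclipse condition \cite{Ik,Mor}. For $k\in\{1,2\}$, let $W_k$ be the set of lines that leave $O_k$ transversally and whose backward trajectory alternates between $O_1$ and $O_2$ forever. Then $W_k$ is a connected analytic arc in the unstable manifold of the orbit of $o$. Its lines are the rays of a dispersing wave front, and each point of $O_i$, $i\ne k$, lies on exactly one of them. Hence the lines of $W_k$ that meet $O_i$ form a compact subarc. The two end lines of this subarc are tangent to $O_i$, and the others are transversal.

\section{Normal form for the roof function near a homoclinic orbit}\label{sec:normal}

In this section we prove the following proposition. Primes denote objects associated with a second table $h'$.

\begin{proposition}[cf.\ \cite{Os}]\label{prop:conj}
Suppose that $h$ and $h'$ have the same marked length spectrum. Then there are an analytic local diffeomorphism $\Psi$ and an analytic function $\chi$, defined near $\Lambda_\infty$, such that $\Psi o=o'$, $\Psi z_j=z_j'$, $\Psi I=I'\Psi$, and
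\begin{equation}\label{eq:conj}
\Psi T=T'\Psi,\qquad \Psi^*\beta-\beta=d\chi,\qquad \tau'\circ\Psi-\tau=\chi\circ T-\chi .
\end{equation}
\end{proposition}

\subsection{Choice of coordinates}

The map $DT^2(o)$ has eigenvalues $\lambda^{\pm1}$ with $\lambda>1$. By Moser's theorem \cite{Mos}, there are analytic area-preserving coordinates near $o$ in which
\[
T^2(\xi,\eta)=\big(\Delta(x)\xi,\ \Delta(x)^{-1}\eta\big),\qquad x=\xi\eta,\quad \Delta(0)=\lambda .
\]
An analytic germ commuting with this map has only resonant terms, as one sees from a nonresonant term of least degree. If it preserves area, it has the form $(b(x)\xi,\eta/b(x))$. Apply this to the composition of $I$ with $(\xi,\eta)\mapsto(\eta,\xi)$. After rescaling $\xi$ and $\eta$ by reciprocal functions of $x$ and changing signs, we obtain, as in \cite{DKL},
\[
I(\xi,\eta)=(\eta,\xi),\qquad d\beta=\epsilon\,d\xi\wedge d\eta,\quad \epsilon=\pm1 .
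\]
For a large odd number $M$ we have $z_{-M}=(\xi_*,0)$ and $z_M=(0,\xi_*)$. We may assume that $\xi_*>0$ and that the chart contains the ball of radius $2\xi_*$.

Near $z_{-M}$, write $T^{2M}(\xi,\eta)=(\xi^+,\eta^+)$ and set
\[
y=\xi^+\eta^+,\qquad q=\log\xi,\qquad q^+=\log\eta^+ .
\]
The homoclinic intersection is transversal, so $(x,y)$ are coordinates near $z_{-M}$. Preservation of area reads $dq\wedge dx+dq^+\wedge dy=0$. Hence
\[
q\,dx+q^+dy=dE(x,y)
\]
for an analytic function $E$, which determines $T^{2M}$ near $z_{-M}$. Reversibility gives $E(x,y)=E(y,x)$.

\subsection{Properties of the roof function}

Write $\beta=\epsilon\beta_0+d\zeta$, where $\beta_0=\frac12(\xi\,d\eta-\eta\,d\xi)$. Let $\Omega$ be a primitive of $\log\Delta$, and let $\tau_k=\sum_{j<k}\tau\circ T^j$, summed from $j=0$. We have $(T^2)^*\beta_0-\beta_0=-x\,d\log\Delta$. Also $\beta_0=\frac12dx-x\,dq$ near $z_{-M}$, and $(T^{2M})^*\beta_0=y\,dq^+-\frac12dy$. By \eqref{eq:exact}, we can choose the constants $\Omega(0)$ and $E(0,0)$ so that
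\begin{align}
\tau_2&=\epsilon\,(\Omega-x\,\partial_x\Omega)+\zeta\circ T^2-\zeta &&\text{on the chart},\label{eq:roof1}\\
\tau_{2M}&=\epsilon\Big(xq+yq^+-E-\frac{x+y}2\Big)+\zeta\circ T^{2M}-\zeta&&\text{near }z_{-M}.\label{eq:roof2}
\end{align}
Formula \eqref{eq:roof1} is the resonance form of the roof function from \cite[Section 4.2]{EVY}.

\begin{lemma}\label{lem:determine}
For fixed $M$, the marked length spectrum determines $\epsilon$ and the germs of $\Omega$ and $E$.
\end{lemma}

\begin{proof}
Consider the periodic orbit made of $k$ steps of $T^2$ in the chart, an excursion $T^{2M}$, then $l$ steps of $T^2$ and a second excursion. Let $x$ and $y$ be the values of $\xi\eta$ along the two runs. The orbit closes when
\[
k\,\partial\Omega(x)+\log x=2\partial_1E(x,y),\qquad l\,\partial\Omega(y)+\log y=2\partial_2E(x,y).
\]
These are the critical point equations of
\[
A(x,y)=k\Omega(x)+l\Omega(y)+x\log x-x+y\log y-y-2E(x,y).
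\]
By \eqref{eq:roof1} and \eqref{eq:roof2}, the length of the orbit is $\epsilon$ times the critical value.

Fix $d\ge0$, put $l=k+d$, and let $k\to\infty$. The contraction principle gives a solution with
\begin{equation}\label{eq:xy}
(x,y)=c\lambda^{-k}(1,\lambda^{-d})+O(k\lambda^{-2k}),\qquad c=e^{2\partial_1E(0,0)} .
\end{equation}
For $d=0$ the length is $2\epsilon\big(k\Omega(0)-E(0,0)-c\lambda^{-k}(1+o(1))\big)$. This determines $\epsilon$ and the $1$-jets of $\Omega$ and $E$.

Suppose that two tables have the same spectrum, and let $\delta\Omega$, $\delta E$ be the differences of their functions. If these are not both zero, let $\delta\Omega_n$, $\delta E_n$ be their homogeneous parts in the least degree $n\ge2$ in which one of them is nonzero. Interpolate linearly between the two functions $A$. Formula \eqref{eq:xy} holds uniformly along the interpolation, and the derivative of the critical value is
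\[
k\,\delta\Omega(x)+l\,\delta\Omega(y)-2\,\delta E(x,y).
\]
Its integral vanishes. Dividing by $(c\lambda^{-k})^n$, we get
\[
\big(k+l\lambda^{-dn}\big)\delta\Omega_n(1)-2\,\delta E_n(1,\lambda^{-d})=o(1).
\]
Thus $\delta\Omega_n=0$, and $\delta E_n(1,\lambda^{-d})=0$ for every $d$. So $\delta E_n=0$ as well, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conj}]
Use the same $M$ for both tables. Near $o$, and near $z_j$ for odd $j$ with $|j|\ge M$, let $\Psi$ be the identity in normal coordinates, and let $\chi=\zeta'\circ\Psi-\zeta$. Extend them to the other points of $\Lambda_\infty$ by the first and third equations in \eqref{eq:conj}. Lemma~\ref{lem:determine}, together with \eqref{eq:roof1} and \eqref{eq:roof2}, shows that the extensions are consistent. The second equation and the identity $\Psi I=I'\Psi$ hold in the chart. They propagate by \eqref{eq:exact} and $ITI=T^{-1}$.
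\end{proof}

\section{The foliations of two isospectral tables}\label{sec:webs}

In this section, $h$ and $h'$ have the same marked length spectrum, and $\Psi$ is given by Proposition~\ref{prop:conj}. For large $N$, the map $\Psi$ is defined near $\Lambda_N$ and sends it to $\Lambda_N'$.

\begin{definition}
A \emph{weighted foliation} is a pair $(\vartheta,w)$ of analytic functions such that $d\vartheta$ and $w$ do not vanish. Two weighted foliations $(\vartheta,w)$ and $(\tilde\vartheta,\tilde w)$ are \emph{dependent} at $z$ if both $d\vartheta\wedge d\tilde\vartheta$ and $d(w/\tilde w)\wedge d\tilde\vartheta$ vanish identically near $z$. Otherwise they are \emph{independent} at $z$.
\end{definition}

We write $\mc F_j=(\theta,\cos\varphi)\circ T^j$ and $\mc F_j'=(\theta',\cos\varphi')\circ\Psi\circ T^j$. Dependent weighted foliations have the same slope.

\begin{proposition}\label{prop:indep}
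If $h$ and $h'$ are not isometric and $N$ is large, then $\mc F_j$ and $\mc F'_k$ are independent at every point of $\Lambda_N$, for all $j,k\in\Z$.
\end{proposition}

We first continue $\Psi$ along the unstable arcs. The coordinate $\xi$ extends to a parameter on $W_2$ by $\xi(z)=\lambda^j\xi(T^{-2j}z)$, and to $W_1$ by $\xi(z)=\xi(T^{-1}z)$. It identifies each of these arcs with an open interval containing $0$, and the same holds for $h'$. The formula $\Psi=(T')^j\Psi T^{-j}$ extends $\Psi$ analytically to a neighborhood of the lines of $W_k$ whose parameter is also attained on $W_k'$. These lines form a connected arc. The two arcs so obtained contain $o$, $To$ and all $z_j$ with $j\le0$.

\begin{lemma}\label{lem:shift}
If $\mc F_j$ and $\mc F_k'$ are dependent at a point of $\Lambda_\infty$, then $j=k$.
\end{lemma}

\begin{proof}
The points $o$, $To$ and $z_0$ are fixed by $I$. At such a point, $\ker d\theta$ is the $(-1)$-eigenspace of $DI$. Since $\Psi I=I'\Psi$, the slopes of $\mc F_0$ and $\mc F_0'$ agree there. By Lemma~\ref{lem:slopes}, applied to both tables, equality of the slopes of $\mc F_j$ and $\mc F_k'$ at $z_0$ forces $j$ and $k$ to have the same sign or both to vanish. At $o$ and $To$, where the slopes of $\mc F_k$ and $\mc F_k'$ agree for every $k$, it forces $j=k$.

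It remains to consider dependence at $z_0$ with $j,k$ of the same sign. Applying $I$, we may assume that $l=\max(j,k)<0$. Then $\mc F_{j-l}$ and $\mc F'_{k-l}$ are dependent at $z_l$. This line lies on $W_a$ for some $a\in\{1,2\}$ and enters $O_{3-a}$. By Section~\ref{sec:loop}, so does every line of $W_a$ between $z_l$ and the periodic line, and it does so transversally. The same holds for $h'$. Both weighted foliations are therefore analytic along this subarc. By continuation they are dependent at the periodic line, and $j=k$.
\end{proof}

\begin{lemma}\label{lem:isometry}
If $\mc F_0$ and $\mc F_0'$ are dependent at a point $z\in\Lambda_\infty$, then $h$ and $h'$ are isometric.
\end{lemma}

\begin{proof}
Applying $I$ if necessary, we may assume that $z$ lies on some $W_k$ and enters an obstacle $O_i$. Near $z$, the map $\Psi$ satisfies $\sigma'=f(\sigma)$ and $\cos\varphi'=a(\sigma)\cos\varphi$. As it preserves area, $\sin\varphi'=\sin\varphi/\partial f(\sigma)+b(\sigma)$. Now $\sin^2\varphi'+\cos^2\varphi'=1$ is a polynomial identity in $\sin\varphi$, and it gives $b=0$ and $(\partial f)^2=1$.

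Let $\pi(\sigma,\varphi)$ be the line through the point $\sigma$ of $\partial O_i$ with direction $-e(\theta-\varphi)$. This map is analytic for all real $\varphi$. We have shown that
\begin{equation}\label{eq:pi}
\Psi\circ\pi=\pi'\circ\varrho,\qquad \varrho(\sigma,\varphi)=(\pm\sigma+\mathrm{const},\pm\varphi),
\end{equation}
with equal signs.

Move along $W_k$ from $z$ until either the line becomes tangent to $O_i$ or its image becomes tangent to $O_i'$. By Section~\ref{sec:loop}, this happens at a line near which $\Psi$ is still an analytic diffeomorphism. Identity \eqref{eq:pi} continues up to that line. In particular the two tangencies occur together, and \eqref{eq:pi} holds in a full neighborhood of a point $(\sigma_*,\varphi_*)$ with $|\varphi_*|=\pi/2$. Along $\varphi=\varphi_*$, the kernel of $D\pi$ is spanned by $R\,\partial_\sigma+\partial_\varphi$. Comparing kernels in \eqref{eq:pi}, we get $R'(\pm\sigma+\mathrm{const})=R(\sigma)$ near $\sigma_*$. Hence there is an isometry $G$ of the plane with $\pi'\circ\varrho=G\circ\pi$, and $\Psi=G$ on an open set of lines.

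By continuation along $W_k$, we have $\Psi=G$ near one of $o$ and $To=Jo$. Both maps commute with $J=IT^{-1}$, so they agree near both lines. Continuing along $W_1$, we find that they agree near $z_0$, and then near $z_1=Jz_0$. Thus $G$ conjugates the reflection in each obstacle to the corresponding reflection for $h'$, on an open set of lines. A non-perpendicular collision point is the intersection of the incoming and outgoing lines. So $G$ maps an arc of each $\partial O_j$ into $\partial O_j'$, and $G(O_j)=O_j'$ by analyticity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
By invariance it is enough to treat $k=0$. Suppose that, for arbitrarily large $N$, the foliations $\mc F_{j_N}$ and $\mc F_0'$ are dependent at some $y_N\in\Lambda_N$. Their slopes agree, so $j_N$ is bounded by Lemma~\ref{lem:slopes} and compactness. Along a subsequence, $j_N=j$ and $y_N\to z\in\Lambda_\infty$. By the identity theorem, $\mc F_j$ and $\mc F'_0$ are dependent at $z$. Lemmas~\ref{lem:shift} and~\ref{lem:isometry} show that the tables are isometric.
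\end{proof}

\section{The cohomological equation in a neighborhood of a horseshoe}\label{sec:estimate}

In this section we prove the main estimate. Let $T$ be an analytic area-preserving map near a hyperbolic Cantor set $\Lambda\subset\mc L$ that satisfies \eqref{eq:perfect}. Let $(\theta^\nu,w^\nu)$, $\nu=1,2$, be weighted foliations near $\Lambda$, with $\theta^\nu$ taking values in a finite union of circles. We make two assumptions at every $z\in\Lambda$.
\begin{itemize}
\item[(H1)] For each $\nu$, the slopes $t^\nu_j(z)$ of $\theta^\nu\circ T^j$ are defined and strictly decreasing in $j$.
\item[(H2)] The foliations $(\theta^1,w^1)\circ T^j$ and $(\theta^2,w^2)\circ T^k$ are independent at $z$ for all $j,k$.
\end{itemize}

Let $U_\rho$ be the complex $\rho$-neighborhood of $\Lambda$, and let $|f|_\rho=\sup_{U_\rho}|f|$. Fix $r_0>0$ such that all the data are holomorphic on $U_{r_0}$. Given holomorphic functions $n^\nu$ on $\theta^\nu(U_{r_0})$ and $u$ on $U_{r_0}$, put $F^\nu=w^\nu\cdot(n^\nu\circ\theta^\nu)$, and define $g$ by
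\begin{equation}\label{eq:cohom}
F^1+F^2=u\circ T-u+g .
\end{equation}
We fix once and for all countable dense sets of real points in $\mc L$ and in the circles, and call their elements \emph{marked points}.

\begin{theorem}\label{thm:estimate}
There is $K\ge1$ with the following property. For every sufficiently small $s>0$, there are a constant $C$ and finite sets of marked points $Z\subset U_{s/K}$ and $Z^\nu\subset\theta^\nu(U_{s/K})$ such that, for all $n^1,n^2,u$,
\[
|n^1\circ\theta^1|_{s/K}+|n^2\circ\theta^2|_{s/K}+|u|_{s/K}\le C\Big(\max_{Z^1}|n^1|+\max_{Z^2}|n^2|+\max_Z|u|+|g|_{Ks}\Big).
\]
\end{theorem}

\subsection{Bidiscs and cuts}

Choose $e^u,e^s$ continuously on $\Lambda$ so that $t^1_0\equiv0$. Then $DT\,e^u=\pm\mu\,e^u\circ T$ and $DT\,e^s=\pm\mu^{-1}e^s\circ T$ for a continuous function $\mu>0$, and
\[
t^\nu_j(Tz)=t^\nu_{j+1}(z)+\log\mu(z).
\]
By compactness there are $0<\Gamma\le1\le L$ with
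\[
\Gamma\le t_j^\nu-t^\nu_{j+1}\le L,\qquad |t_0^\nu|\le L .
\]
In particular $\Gamma\le\log\mu\le L$. We refer to all the numbers $t_j^\nu(z)$ as the \emph{slopes at $z$}.

For $z\in\Lambda$ consider the complex bidiscs
\[
P(z;\ell,t)=\big\{z+\xi e^u+\eta e^s:\ |\xi|\le se^{\ell+t},\ |\eta|\le se^{\ell-t}\big\}.
\]
We call $\ell$ the \emph{level}. The differential of $T$ preserves the level and replaces $t$ by $t+\log\mu(z)$. By Hadamard's theorem, for a function $v$ holomorphic on a large ball about $z$,
\begin{equation}\label{eq:convex}
\log\sup_{P(z;\ell,t)}|v|\quad\text{is a convex function of }(\ell,t).
\end{equation}

Write $F^\nu_j=F^\nu\circ T^j$. The \emph{cut} at $t$ is the finite sum
\[
u_{z,t}=u+\sum_{\nu=1,2}\Bigg(\sum_{j\ge0,\ t^\nu_j(z)>t}F^\nu_j-\sum_{j<0,\ t_j^\nu(z)\le t}F_j^\nu\Bigg).
\]
It does not change while $t$ moves between consecutive slopes, and it increases by $F_j^\nu$ when $t$ decreases past $t_j^\nu(z)$. Equation \eqref{eq:cohom} gives
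\begin{equation}\label{eq:equivariant}
u_{Tz,\,t+\log\mu(z)}\circ T=u_{z,t}-g .
\end{equation}

Let $\mc N(\ell)$ be the supremum, over $z\in\Lambda$, of $|F^\nu|$ on $P(z;\ell,t_0^\nu(z))$ for $\nu=1,2$, and of $|u_{z,t}|$ on $P(z;\ell,t)$ for $|t|\le L$.

Below, $\ell\le1$ and $|t|\le4L$, so only boundedly many iterates of $T$ occur. We take $K$, independent of $s$, so large that all the bidiscs and iterates used lie in $U_{Ks}$. For small $s$, all functions that we consider are holomorphic on balls much larger than these bidiscs. We say that a function is \emph{controlled} on a set if it is bounded there by
\[
C\big(\mc N(0)+|g|_{Ks}\big),
\]
where $C$ may depend on $s$ but not on $z$, $t$, $n^\nu$ or $u$. We write $o(1)$ for nonnegative quantities that tend to $0$ with $s$, uniformly in these variables.

\begin{lemma}\label{lem:basic}
Let $|t|,|t'|,|t^\nu_j(z)|\le4L$.
\begin{enumerate}
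\item $F_j^\nu$ is bounded by $C\mc N(0)$ on $P\big(z;-\frac12(t-t_j^\nu(z))^2-o(1),t\big)$.
\item $u_{z,t}$ is controlled on $P\big(z;-\frac12(t-t')^2-o(1),t'\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta=\theta^\nu\circ T^j$, $t_*=t_j^\nu(z)$ and $m=|d\vartheta(e^u)\,d\vartheta(e^s)|^{1/2}$. The linear part of $\vartheta$ maps $P(z;\ell,t)$ onto the disc about $\vartheta(z)$ of radius
\begin{equation}\label{eq:radius}
2sm\,e^\ell\cosh(t-t_*).
\end{equation}
The image under $\vartheta$ itself lies between two discs whose radii differ from this by factors $1\pm o(1)$. Since $T$ preserves area, $m$ is also the corresponding number for $\theta^\nu$ at $T^jz$. So $n^\nu$ is bounded by $C\mc N(0)$ on the disc of radius $2sm(1-o(1))$. Part (1) follows from $\log\cosh x\le x^2/2$.

For $t'=t$, part (2) follows by applying \eqref{eq:equivariant} until $t$ is moved into $[-L,L]$. In general, $u_{z,t}-u_{z,t'}$ is, up to sign, a sum of terms $F_j^\nu$ with slopes between $t$ and $t'$. Part (1) applies to each of them.
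\end{proof}

Since $u$ differs from $u_{z,0}$ by terms with slopes in $[-L,L]$, part (1) lets us enlarge $K$ so that
\begin{equation}\label{eq:small}
|n^1\circ\theta^1|_{s/K}+|n^2\circ\theta^2|_{s/K}+|u|_{s/K}\le C\mc N(0).
\end{equation}

\subsection{A gain of analyticity}

The next lemma is the main step. It is the only place where we use that $\Lambda$ contains more than one orbit.

\begin{lemma}\label{lem:gap}
For every $a\in(0,1]$ there is $c(a)>0$ such that the following holds for small $s$. If $|t|\le3L$ and no slope at $z$ lies in $(t-a,t+a)$, then $u_{z,t}$ is controlled on $P(z;c(a),t)$.
\end{lemma}

\begin{proof}
Put $v=u_{z,t}$, and rescale $\xi,\eta$ so that $P(z;0,t)$ is the unit bidisc. By \eqref{eq:perfect}, there is $z^*\in\Lambda$ whose rescaled coordinates are $o(1)$-close to $(d,0)$, where $d$ is real and
\[
\kappa_1a\le|d|\le a/4 .
\]
Here $\kappa_1>0$ does not depend on $s$, $z$ or $t$.

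The slopes and the vectors $e^u,e^s$ at $z^*$ are $o(1)$-close to those at $z$. Hence $v=u_{z,t'}=u_{z^*,t'}$ whenever $|t'-t|\le a/2$. By Lemma~\ref{lem:basic}, there is $\ve=o(1)$ such that $v$ is controlled, say by $B$, on each of the bidiscs $P(z;-\ve,t')$ with $|t'-t|\le a/2$ and on their translates by $(d,0)$.

Write $v=\sum_kv_k(\xi)\eta^k$. Cauchy's inequalities give
\begin{align*}
|v_k(\xi)|&\le B\big(e^{2\ve}|\xi|\big)^k&&\text{if }e^{-a/3}\le|\xi|\le e^{a/3},\\
|v_k(\xi)|&\le B\big(e^{2\ve}|\xi-d|\big)^k&&\text{if }e^{-a/3}\le|\xi-d|\le e^{a/3}.
\end{align*}
On the arc of the unit circle where $\operatorname{Re}(\xi d)\ge|d|/2$, we have
\[
e^{-a/3}\le|\xi-d|\le e^{-|d|/4}.
\]
Thus the function $f_k(\xi)=v_k(\xi)/(Be^{2\ve k}\xi^k)$ is bounded by $1$ on the first annulus and by $e^{-k\kappa_1a/4}$ on this arc. By the two-constants theorem, there is $c=c(a)\in(0,a/6)$ such that $|f_k|\le e^{-4ck}$ for $e^{-a/6}\le|\xi|\le e^{a/6}$.

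If $\ve\le c/2$, $|\xi|=e^c$ and $|\eta|\le e^c$, we obtain $|v|\le B\sum_ke^{-ck}$. The maximum principle finishes the proof.
\end{proof}

We now carry this gain to the slopes themselves.

\begin{lemma}\label{lem:cross}
For every $a\in(0,1]$ there are $\gamma(a)\in(0,a/4)$ and $c_1(a)>0$ such that the following holds for small $s$. Suppose that $|t|\le2L$ and that all slopes at $z$ in $(t-2a,t+2a)$ lie within $\gamma(a)$ of $t$. Then $u_{z,t+a}$ and $u_{z,t-a}$ are controlled on $P(z;c_1(a),t)$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(a)$ and $c=c(a/2)$. By Lemma~\ref{lem:gap}, $u_{z,t\pm a}$ is controlled on $P(z;c,t\pm a)$. This function equals $u_{z,t\pm2\gamma}$. So by Lemma~\ref{lem:basic} it is also controlled on $P(z;-9\gamma^2,t\mp2\gamma)$ when $s$ is small. By \eqref{eq:convex}, it is controlled on $P(z;\ell,t)$ with
\[
\ell=\frac{2\gamma c-9a\gamma^2}{a+2\gamma}.
\]
This level is positive if $\gamma$ is chosen small enough.
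\end{proof}

When slopes of the two foliations nearly coincide, Lemma~\ref{lem:cross} controls only the sum of the corresponding terms. Assumption (H2) lets us separate them.

\begin{lemma}\label{lem:separate}
Fix $c\in(0,1]$ and let $s$ be small. Let $F$ and $\tilde F$ be two of the functions $F^\nu_j$, with different values of $\nu$ and with slopes $t_*,\tilde t\in[-3L,3L]$ at $z$. If $F+\tilde F$ is controlled on $P(z;c,t_*)$, then $F$ is controlled on $P(z;c/2,t_*)$.
\end{lemma}

\begin{proof}
Write $F=w\cdot n(\vartheta)$ and $\tilde F=\tilde w\cdot\tilde n(\tilde\vartheta)$. Let $Y$ be the Hamiltonian vector field of $\tilde\vartheta$. Since $Y\tilde\vartheta=0$,
\begin{equation}\label{eq:ode}
\mathfrak a\,\partial n(\vartheta)+\mathfrak b\,n(\vartheta)=\frac{\tilde w}{w}\,Y\Big(\frac{F+\tilde F}{\tilde w}\Big),\qquad \mathfrak a=Y\vartheta,\quad\mathfrak b=\frac{Y(w/\tilde w)}{w/\tilde w}.
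\end{equation}
The right side is controlled on $P(z;0.9c,t_*)$ by Cauchy's inequalities. By (H2), $\mathfrak a$ and $\mathfrak b$ are not both identically zero.

Let $D(\ell)$ be the disc about $\vartheta(z)$ of radius $2sme^\ell$, with $m$ as in \eqref{eq:radius}. The linear part of $\vartheta$ maps a diagonal disc of $P(z;0.9c,t_*)$ onto $D(0.9c)$. By shrinking and translating this disc slightly, we obtain a disc in the same bidisc on which $(\mathfrak a,\mathfrak b)$ is not identically zero, and which $\vartheta$ maps injectively onto a set containing $D(0.8c)$. Restricted to it, \eqref{eq:ode} is a linear differential equation for $n$ on $D(0.8c)$.

Choose a circle between $\partial D(0.6c)$ and $\partial D(0.8c)$, and a path joining it to $D(-1)$, that avoid the zeros of $\mathfrak a$. If $\mathfrak a$ vanishes identically on the chosen disc, avoid the zeros of $\mathfrak b$ instead. The function $n$ is controlled on $D(-1)$. By Gronwall's inequality, or by division in the second case, it is controlled on the circle. By the maximum principle it is controlled on $D(0.6c)$, and so $F$ is controlled on $P(z;c/2,t_*)$.

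All these inclusions have room to spare, so the same disc, circle and path serve for every point of $\Lambda$ near $z$. Only finitely many pairs of indices occur. Compactness of $\Lambda$ therefore makes the constant uniform.
\end{proof}

\begin{proposition}\label{prop:gain}
There is $c>0$ such that $\mc N(c)\le C\big(\mc N(0)+|g|_{Ks}\big)$ for all small $s$.
\end{proposition}

\begin{proof}
Let $t_*=t^\nu_j(z)\in[-2L,2L]$ and $F=F_j^\nu$. We claim that $F$, and the cuts immediately above and below $t_*$, are controlled on $P(z;c,t_*)$ for a uniform $c>0$. Put $\gamma=\gamma(\Gamma/4)$.

Suppose first that no slope of the other foliation lies within $\gamma$ of $t_*$. Lemma~\ref{lem:cross} with $a=\gamma/2$ controls the two cuts, and $F$ is their difference.

Suppose next that such a slope exists, and let $\tilde F$ be the corresponding term. There are no further slopes within $\Gamma/2$ of $t_*$. Lemma~\ref{lem:cross} with $a=\Gamma/4$ controls $v_\pm=u_{z,t_*\pm a}$ at a positive level, and $v_--v_+=F+\tilde F$. Lemma~\ref{lem:separate} then controls $F$ at a positive level. The cuts immediately above and below $t_*$ are among $v_+$, $v_-$, $v_++F$ and $v_--F$. This proves the claim.

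The claim bounds the terms $F^\nu$ in $\mc N(c)$. If $|t|\le L$, then $t$ lies between two consecutive slopes $t_1\le t<t_2$ in $[-2L,2L]$. The claim controls $u_{z,t}$ on $P(z;c,t_1)$ and on $P(z;c,t_2)$. By \eqref{eq:convex}, it is controlled on $P(z;c,t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Fix a small $s$. By \eqref{eq:small}, it suffices to bound $\mc N(0)$ by the right side of the inequality. If no finite sets and no constant do this, there is a sequence of triples $(n^1,n^2,u)$ such that $\mc N(0)=1$, $|g|_{Ks}\to0$, and the values at each marked point of $U_{s/K}$ and $\theta^\nu(U_{s/K})$ tend to $0$. By \eqref{eq:small} and Vitali's theorem, $u$ and $F^\nu$ tend to $0$ locally uniformly on $U_{s/K}$.

For the $i$th triple, choose one of the functions $v_i$ in the definition of $\mc N(0)$ whose modulus exceeds $1/2$ somewhere on its bidisc $P(y_i;0,t_i)$. Passing to a subsequence, we may assume that $y_i\to z$, $t_i\to t$, and that all $v_i$ are given by the same formula. Then $v_i\to0$ near $z$. By Proposition~\ref{prop:gain}, the $v_i$ are uniformly bounded on $P(z;c/2,t)$. They therefore tend to $0$ uniformly on $P(z;c/4,t)$. This bidisc contains $P(y_i;0,t_i)$ for large $i$, a contradiction.
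\end{proof}

\section{Length spectrum rigidity}\label{sec:rigidity}

In this section we prove Theorem~\ref{thmA} and its corollaries.

\subsection{Nearby pairs of isospectral tables}

A \emph{type} is a triple $(N,U,r)$, where $N$ is an integer, $r>0$ is rational, and $U$ is a finite union of closed balls in the complexification of $\mc L$ with rational centers and radii. There are countably many types.

\begin{definition}
A \emph{matched pair} of type $(N,U,r)$ is a quadruple $\mathbf p=(h,h',\Psi,\chi)$ with the following properties. The tables $h,h'$ are holomorphic near the strip $\{|\operatorname{Im}\theta|\le r\}$. The maps $\Psi,\chi$ are holomorphic near $U$ and real at real points. The set $\Lambda_N$ lies in the interior of $U$, the map $\Psi$ sends it to $\Lambda_N'$ preserving itineraries, and \eqref{eq:conj} holds near it.

We call $\mathbf p$ \emph{nondegenerate} if the conclusion of Proposition~\ref{prop:indep} holds on $\Lambda_N$.
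\end{definition}

The matched pairs of a given type form a separable metric space for the uniform distance on $U$ and on the strip. An \emph{evaluation} $\Pi$ records the values of $h,h',\Psi,\chi$ at finitely many marked points. There are countably many evaluations, and each takes values in a finite product of lines and cylinders.

\begin{proposition}\label{prop:local}
For every nondegenerate matched pair $\mathbf p$ there are an evaluation $\Pi$ and constants $\delta,\alpha,C>0$ with the following property. Every matched pair $\tilde{\mathbf p}$ of the same type within distance $\delta$ of $\mathbf p$ satisfies
\[
\|\tilde h-h\|_\infty\le C\operatorname{dist}(\Pi\tilde{\mathbf p},\Pi\mathbf p)^\alpha .
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be the horseshoe $\Lambda_N$ of $h$, and fix a small $r_0$. If $\delta$ is small, each ball of radius $r_0$ centered on $\Lambda$ contains a point of the horseshoe of $\tilde h$. By analytic continuation, equations \eqref{eq:conj} for $\tilde{\mathbf p}$ hold on $U_{r_0}$.

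\emph{Step 1: linearization.} A dot denotes the difference between an object for $\tilde{\mathbf p}$ and the same object for $\mathbf p$. Put
\[
D=\big(\dot h\circ\theta,\ \dot h'\circ\theta'\circ\Psi,\ \dot\Psi,\ \dot\chi\big),\qquad |D|_{r_0}\le C\delta .
\]
We write $\simeq$ for equality up to Taylor remainders that are quadratic in $D$ and its derivatives. Let $K$ be given by Theorem~\ref{thm:estimate} for the foliations $\mc F_0$ and $\mc F_0'$, with their weights multiplied by $2$ and $-2$. Its hypotheses hold by Lemma~\ref{lem:slopes} and nondegeneracy. By Cauchy's inequalities, there is $K_1\ge K$, independent of $s$, such that these remainders are bounded on $U_{Ks}$ by $C_s|D|_{K_1s}^2$, provided $\delta$ is small in terms of $s$.

The generating function $S$ changes by $f=-2\dot h(\theta)\cos\varphi$, and $\partial_2S=-p^+$. Hence
\[
\dot\tau\simeq f+\beta(\dot T),\qquad \dot\tau'\simeq f'+\beta(\dot T'),
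\]
where $f'=-2\dot h'(\theta')\cos\varphi'$. The first and third equations in \eqref{eq:conj} give
\begin{align*}
\dot\Psi\circ T+D\Psi\,\dot T&\simeq\dot T'\circ\Psi+DT'\,\dot\Psi,\\
\dot\tau'\circ\Psi+d\tau'(\dot\Psi)-\dot\tau&\simeq\dot\chi\circ T+d\chi(\dot T)-\dot\chi .
\end{align*}
By \eqref{eq:exact} and \eqref{eq:conj},
\[
d\tau'(\dot\Psi)=\beta(DT'\,\dot\Psi)-\beta(\dot\Psi),\qquad d\chi(\dot T)=\beta(D\Psi\,\dot T)-\beta(\dot T).
\]
Substituting, we see that all terms containing $\dot T$ or $\dot T'$ cancel. We are left with
\begin{equation}\label{eq:linear}
f'\circ\Psi-f\simeq u\circ T-u,\qquad u=\dot\chi-\beta(\dot\Psi).
\end{equation}
Write $\Psi=(\Psi_1,\Psi_2)$ in the coordinates $(\psi,p)$, so that $u=\dot\chi+\Psi_2\dot\Psi_1$. The second equation in \eqref{eq:conj} gives
\begin{equation}\label{eq:du}
du\simeq\dot\Psi_1\,d\Psi_2-\dot\Psi_2\,d\Psi_1 .
\end{equation}

\emph{Step 2: absorbing the remainder.} Equation \eqref{eq:linear} is \eqref{eq:cohom} with $n^1=\dot h$, $n^2=\dot h'$ and $|g|_{Ks}\le C_s|D|^2_{K_1s}$. So Theorem~\ref{thm:estimate} bounds the first two components of $D$, and $u$, on $U_{s/K}$. Since $D\Psi$ is invertible, \eqref{eq:du} then bounds $\dot\Psi$ on $U_{s/2K}$, and $\dot\chi=u+\beta(\dot\Psi)$. Thus $X=|D|_{s/2K}$ satisfies
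\begin{equation}\label{eq:X}
X\le C_s\big(\operatorname{dist}(\Pi\tilde{\mathbf p},\Pi\mathbf p)+|D|_{K_1s}^2\big)
\end{equation}
for an evaluation $\Pi$ depending on $\mathbf p$ and $s$.

Now fix $s$ so small that $\log(2KK_1)\le\frac14\log(2Kr_0/s)$. Hadamard's three circles theorem, applied on the complex lines through each point of $\Lambda$, gives $|D|_{K_1s}\le X^{3/4}|D|_{r_0}^{1/4}$. Therefore
\[
|D|^2_{K_1s}\le X^{3/2}|D|_{r_0}^{1/2}\le X\,|D|_{r_0}\le C\delta X .
\]
For small $\delta$ this term is absorbed in \eqref{eq:X}, and $X\le C\operatorname{dist}(\Pi\tilde{\mathbf p},\Pi\mathbf p)$.

\emph{Step 3: continuation along the obstacles.} The orbits in $\Lambda$ visit all three obstacles. So each $\dot h_i$ is bounded by $X$ on a fixed complex disc, and it is bounded by $\delta\le1$ on the strip. The two-constants theorem gives $\|\dot h\|_\infty\le X^\alpha$ for some $\alpha>0$.
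\end{proof}

\subsection{Proofs of the main results}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $h$ is not spectrally determined, then by Propositions~\ref{prop:conj} and~\ref{prop:indep} it is the first component of a nondegenerate matched pair of some type.

Fix a type, an evaluation $\Pi$ and an integer $k\ge1$. Consider the nondegenerate matched pairs of this type for which Proposition~\ref{prop:local} holds with $\Pi$, $\delta=\alpha=1/k$ and $C=k$. By separability, they can be divided into countably many sets of diameter at most $1/k$. On each of these sets, $h$ is a $(1/k)$-H\"older function of $\Pi\mathbf p$, which ranges over a bounded subset of a space of some finite dimension $d$. The corresponding tables therefore form a set of upper box dimension at most $kd$. There are countably many choices of the type, $\Pi$ and $k$, and every nondegenerate matched pair occurs for one of them.
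\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
Let $\mc E$ be the uniform closure of one of the sets in Theorem~\ref{thmA}. It has finite upper box dimension, and its intersection with $\mc H_r^3$ is closed. If $d$ exceeds this dimension, then $\mc E$ meets every $d$-dimensional affine subspace in a set of Lebesgue measure zero. So in any infinite-dimensional closed affine subspace of $\mc H_r^3$, the set $\mc E$ is nowhere dense and is shy in the sense of \cite{HSY}. A countable union of shy sets is shy. This proves the case $m=3$.

Let $m>3$. By the same argument, for a residual and prevalent set of tables, all the triples $(O_1,O_2,O_k)$ are spectrally determined. We may also require that $O_1$ have no axis of symmetry. Indeed, if $a_n$ are the Fourier coefficients of $h_1$, an axis of symmetry forces $a_2^3\,\overline{a_3}^{\,2}$ to be real, and this is a nontrivial algebraic condition.

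Suppose that $h$ has these properties and that $h'$ has the same marked length spectrum. For each $k\ge3$, an isometry $G_k$ takes $(O_1,O_2,O_k)$ to $(O_1',O_2',O_k')$. The isometry $G_3^{-1}G_k$ preserves $O_1$ and $O_2$, so it fixes the shortest segment between them. It is not the reflection in the line of that segment, so it is the identity. Hence $G_3$ takes $h$ to $h'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
The isometric copies of a table form a countable union of sets of upper box dimension at most three. Any other table with the same marked length spectrum is not spectrally determined, so it belongs to the set in Theorem~\ref{thmA}.
\end{proof}

\end{document}
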